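# Holm's procedure controls directional errors under arbitrary Gaussian correlation, with step-down confidence regions for excursion sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** Confidence regions for an excursion set are valid exactly when the sign declarations behind them control the directional familywise error rate. Shaffer proved in 1980 that Holm's step-down procedure has this property for independent normal statistics, and the general correlated case has remained open. We prove it for multivariate normal and multivariate $t$ statistics, for every correlation matrix, mean vector and level. We then show that the corresponding statement for the step-down maximum procedure is false. Finally we repair that procedure. The result is a tuning-free confidence region for any Boolean combination of excursion sets of a random field. It is valid uniformly in the signal, and asymptotically exact for a single excursion set and for combinations whose boundaries cross transversally.

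## 1. Introduction

A signal $\theta$ on a domain $S$ is observed with noise. Confidence regions for its excursion set are random sets $\hat U,\hat L$ with

$$P\big(\hat U\subseteq\{\theta>0\},\ \hat L\subseteq\{\theta<0\}\big)\ge 1-\alpha. \tag{1}$$

They are usually obtained by thresholding an estimate at $\pm q$. Sommerfeld, Sain and Schwartzman [15] and Telschow, Ren and Schwartzman [16] identified the asymptotically correct $q$. Maullin-Sapey, Schwartzman and Nichols [9] treated intersections and unions. Maullin-Sapey and Telschow [10] removed the differentiability assumptions and gave upper and lower coverage bounds for symmetric differences.

These results are asymptotic for a fixed signal, and $q$ depends on the unknown boundary of the set. Inverting a simultaneous confidence band [11] is valid for every signal, but it pays for multiplicity over all of $S$. One would like a threshold that is computed from the data, adapts to the boundary, and is valid for every signal.

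The natural candidate is a step-down rule: discard the locations already decided, recompute the threshold, and repeat. However, (1) forbids wrong signs as well as rejections of true zeros. The usual proof for step-down procedures does not cover wrong signs.

### 1.1 The directional error problem

Let $R$ be any $n\times n$ correlation matrix. We consider two models.

* **(Z)** $X\sim N_n(\mu,R)$, with p-values $p_i=P(|N(0,1)|>|X_i|)$.
* **(T)** $X\sim N_n(\mu,\sigma^2R)$ and, independently, $Q\sim\sigma^2\chi^2_\nu$ for an integer $\nu\ge1$, with p-values $p_i=P(|t_\nu|>|X_i|\sqrt{\nu/Q})$.

Model (T) covers every finite family of contrasts in a normal linear model.

Holm's procedure [8] orders the p-values and rejects the $k$-th hypothesis if $p_{(l)}\le\alpha/(n-l+1)$ for all $l\le k$. For each rejected $i$ we declare that $\mu_i$ is nonzero with the sign of $X_i$. An *error* occurs if some declaration is false, that is, if $X_i\mu_i\le0$ for some rejected $i$.

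**Previous results.** Shaffer [14] proved $P(\text{error})\le\alpha$ for independent statistics, under conditions that the normal family satisfies. She also showed that the bound fails for independent Cauchy statistics. Holm extended her result to certain conditionally independent normal settings (see [6]). Finner [4] treated a large class of closed tests under independence or conditional independence. Further proofs and extensions are in [13, 6, 7]. Westfall, Bretz and Tobias [17] examined dependent cases, largely numerically.

For general $R$, the available substitute has been Holm's procedure on the $2n$ one-sided hypotheses. It compares $p_{(l)}$ with $2\alpha/(2n-l+1)$. These thresholds stay below $2\alpha/n$, whereas the two-sided thresholds rise to $\alpha$. Without distributional assumptions only a slight improvement is possible [1].

Gaussianity does not settle such questions automatically. The Benjamini–Hochberg procedure can fail for correlated two-sided Gaussian tests [3].

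### 1.2 New results

**Theorem 1.** *In models (Z) and (T), for every $n$, $\mu$, $R$ and $\alpha\in(0,1)$, Holm's procedure satisfies*

$$P(\text{error})\ \le\ \alpha\,P(X_i\mu_i\le 0\text{ for some }i)\ \le\ \alpha .$$

The bound is sharp: take $\mu_1=0$ and let the other means tend to infinity.

**Corollary 2.** *Suppose several images are observed on a finite set of locations, and their statistics jointly follow (Z) or (T) with unknown $R$. Apply Holm's procedure to all the statistics. For a Boolean combination of the excursion sets, let $\hat U$ be the set of locations that the declared signs force to lie inside it, and $\hat L$ the set they force to lie outside. With probability at least $1-\alpha$, these regions are correct simultaneously for all Boolean combinations.*

The corollary is immediate, since true declarations have only true consequences.

To benefit from strong correlation, or to work on a continuum, one would use the *step-down maximum procedure* [18, 12]. Let $X=\mu+Z$, where $Z$ is centred Gaussian with known covariance. Let $c(A)$ be the $(1-\alpha)$-quantile of $\max_{i\in A}|Z_i|$. Starting from the full index set $A$, declare the sign of every $i\in A$ with $|X_i|>c(A)$, remove these indices, and repeat.

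**Theorem 3.** *There are examples in which the step-down maximum procedure has $P(\text{error})>\alpha$:*

*(a) for every $\alpha\in(0,1)$, with unequal variances;*

*(b) for every $\alpha$ sufficiently close to $1$, with equal variances.*

Part (a) concerns thresholding an unstandardized image. Part (b) shows that even after standardization there is no analogue of Theorem 1 valid at all levels.

Theorem 4, stated in Section 4, repairs the procedure by discounting decided locations gradually. It applies to arbitrary Boolean combinations on arbitrary domains. It is valid in finite samples for any known noise law. With a bootstrap it is asymptotically valid uniformly in the signal, and its threshold is asymptotically no larger than the quantile computed on the true boundary.

## 2. Proof of Theorem 1

We share a budget $\alpha$ among the coordinates whose *observed* sign is wrong. We then show that each coordinate's expected share is at least its probability of causing the first error.

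The comparison is made conditionally along regression lines, as in the conditional calibration of Fithian and Lei [5]. Conditioning on a wrong sign is used under independence in [6, 7]. The new ingredients are a deterministic counting bound, which comes from $|R_{ij}|\le1$, and a sharing rule that also handles the far tail.

### 2.1 Notation

By scaling, take $\sigma=1$. We may assume that $R$ is positive definite. Indeed, replace $X$ by $\mu+\sqrt{1-\delta^2}(X-\mu)+\delta\xi$, with $\xi$ an independent standard normal vector, and let $\delta\to0$. Both events in the theorem are determined by the signs of the $X_i$ and of the $p_i-\alpha/k$. These quantities are almost surely nonzero, so both probabilities converge.

A sample point is $\omega=x$ in (Z), and $\omega=(x,Q)$ with $Q>0$ in (T). For $u\ge0$, let $p_\omega(u)$ be the p-value that a coordinate of absolute value $u$ would receive at $\omega$. It decreases in $u$, and in (T) it increases in $Q$. Put $K_\omega(u)=\#\{j:|x_j|\le u\}$. Holm's procedure rejects $i$ exactly when

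$$K_\omega(u)\,p_\omega(u)\le\alpha\qquad\text{for all }u\ge|x_i|. \tag{2}$$

The set of sample points at which $i$ is rejected is closed, and $x_i\neq0$ on it.

A *false claim* is a pair $a=(i,\epsilon)$ with $\epsilon=\pm1$ and $\epsilon\mu_i\le0$. Thus a zero mean gives two false claims and a nonzero mean gives one. Write $W_a(\omega)=\epsilon x_i$, and define

$$B(\omega)=\{a:W_a(\omega)>0\}.$$

Distinct members of $B(\omega)$ involve distinct coordinates. For $a=(i,\epsilon)$ and $b=(j,\epsilon')$, put $\rho_{ab}=\epsilon\epsilon'R_{ij}$. Then $\rho_{ab}=\rho_{ba}$, and $\rho_{ab}<1$ when $a\ne b$.

Let $E_a$ be the closed set on which the coordinate of $a$ is rejected, $W_a\ge0$, and $W_a\ge W_b$ for every false claim $b$. If any false claim is declared, then so is one with the largest $W_a$. Hence

$$\{\text{error}\}=\bigcup_a E_a. \tag{3}$$

**Lemma A (counting).** *Let $\omega'\in E_a$ and $r\ge W_a(\omega')$. If $\|x-x'\|_\infty\le r$, then $|B(\omega)|\,p_{\omega'}(r)\le\alpha$.*

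*Proof.* If $b\in B(\omega)$, then $-r<W_b(\omega')\le W_a(\omega')\le r$. So $|B(\omega)|\le K_{\omega'}(r)$, and (2) applies. ∎

### 2.2 Lines

For $a=(i,\epsilon)$, the *$a$-line* through $\omega$ is the curve $t\mapsto\omega(t)$ given by

$$x(t)=x+(t-W_a(\omega))\,\epsilon Re_i .$$

In (T) we also set $Q(t)=V-t^2$, where $V=Q+x_i^2$ and $|t|<\sqrt V$. Along this line $W_a=t$, and $W_b$ is affine in $t$ with slope $\rho_{ab}$. Since $|R_{ij}|\le 1$,

$$\|x(t)-x(t')\|_\infty\le|t-t'|. \tag{4}$$

The line is determined by $x-x_iRe_i$ and, in (T), by $V$. The vector $X-X_iRe_i$ is independent of $(X_i,Q)$. So, given the line $\ell$, the variable $W=W_a$ has a law $P_\ell$ with density proportional to

$$e^{\lambda t}e^{-t^2/2}\quad\text{in (Z)},\qquad e^{\lambda t}(V-t^2)^{\nu/2-1}\,1_{\{t^2<V\}}\quad\text{in (T)},$$

where $\lambda=\epsilon\mu_i\le0$.

**Lemma B (tails).** *On any $a$-line the following hold.*

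*(i) For each parameter value $\tau>0$,*

$$P_\ell(W\ge\tau)\le p_{\omega(\tau)}(\tau)\,P_\ell(W>0).$$

*(ii) Let $t_0>0$ be a parameter value, let $h,u\ge0$, and suppose $p_{\omega(t_0)}(u)\le\frac12$. Then*

$$P_\ell(W\ge t_0+h+u)\le E_\ell\big[\,p_{\omega(t_0)}(h+W-t_0)\,;\,W>t_0\big].$$

*Proof.* Multiplying a density by a nonincreasing function and renormalizing makes the law stochastically smaller. We use this in both parts.

(i) Equality holds when $\lambda=0$. In (T), this is because $W\sqrt{\nu/(V-W^2)}$ then has the $t_\nu$ law and is independent of $V$. The factor $e^{\lambda t}$ can only decrease $P_\ell(W\ge\tau\mid W>0)$.

(ii) In (T), write $Q_0=V-t_0^2$. If $\nu=1$, the hypothesis says $u\ge\sqrt{Q_0}$. Then $t_0+u\ge\sqrt V$, and the left side is zero. So assume (Z), or (T) with $\nu\ge2$.

Let $Y$ have the law of $W-t_0$ given $W>t_0$. Let $g$ be its density and $F(y)=P(Y>y)$. The density $g$ is log-concave. We claim that

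$$F(y)\le p_{\omega(t_0)}(y)\qquad(y\ge0). \tag{5}$$

In (Z), $g(y)$ is a nonincreasing multiple of $e^{-y^2/2}$, which gives (5). In (T), $g(y)$ is a nonincreasing multiple of $(Q_0-y^2)^{\nu/2-1}$ on $(0,\sqrt{Q_0})$ and vanishes beyond. This follows from

$$\frac{V-(t_0+y)^2}{Q_0-y^2}=1-\frac{2t_0y}{Q_0-y^2}.$$

So for $y<\sqrt{Q_0}$ we get $F(y)\le P\big(|t_\nu|>y\sqrt{\nu/(Q_0-y^2)}\big)\le p_{\omega(t_0)}(y)$. This proves (5).

By (5), the median $y_0$ of $Y$ is at most $u$. By log-concavity, $g(h+y)/g(y)$ is nonincreasing where $g>0$. Put $k=g(h+y_0)/g(y_0)$. For $y$ in the support of $g$, on either side of $y_0$,

$$F(h+y)-F(h+y_0)=\int_y^{y_0}g(h+v)\,dv\ \ge\ k\int_y^{y_0}g(v)\,dv=k\big(F(y)-\tfrac12\big).$$

Since $EF(Y)=\frac12$, it follows that

$$E\,p_{\omega(t_0)}(h+Y)\ \ge\ EF(h+Y)\ \ge\ F(h+y_0)\ \ge\ F(h+u).$$

Multiply by $P_\ell(W>t_0)$. ∎

### 2.3 Sharing the budget

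Let $\tau_a(\omega)$ be the least $t$ at which the $a$-line through $\omega$ lies in $E_a$. Set $\tau_a=\infty$ if the line misses $E_a$. When $\tau_a$ is finite it is attained and positive, and we call the corresponding point $\omega_a\in E_a$ the *anchor*.

Both $\tau_a$ and $\omega_a$ depend only on the $a$-line. They are Borel functions, because $\{\tau_a\le r\}$ is the projection of a $\sigma$-compact set.

Say that $a$ *rules* at $\omega$ if $W_a(\omega)\ge\tau_a(\omega)$ and $W_a(\omega)>W_b(\omega)$ for all $b\neq a$. At most one claim rules. Define

$$C(\omega)=\begin{cases}\{b\in B(\omega):\ |W_b(\omega_a)|\le\tau_a(\omega)\}&\text{if $a$ rules at }\omega,\\ B(\omega)&\text{if no claim rules.}\end{cases}$$

A ruling claim always belongs to $C(\omega)$. Give the share $\beta_b(\omega)=\alpha/|C(\omega)|$ to each $b\in C(\omega)$, and $\beta_b(\omega)=0$ to every other claim. Then

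$$\sum_b\beta_b\le\alpha\,1_{\{B\ne\emptyset\}}. \tag{6}$$

**Lemma C.** *For every false claim $b$ and every $b$-line $\ell$, we have $P_\ell(E_b)\le E_\ell\,\beta_b$.*

*Proof.* Write the line as $\omega(t)$, and let $\tau$ be the value of $\tau_b$ on it. If $\tau=\infty$ there is nothing to prove. Otherwise $\omega(\tau)\in E_b$, and it suffices to show

$$E_\ell\,\beta_b\ge P_\ell(W\ge\tau). \tag{7}$$

Let $D=\{t>0:b\notin C(\omega(t))\}$.

*Case 1: $D$ is empty.* For $0<t\le\tau$, (4) and Lemma A with $r=\tau$ give

$$|C(\omega(t))|\le|B(\omega(t))|\le\alpha/p_{\omega(\tau)}(\tau).$$

For $t>\tau$ the claim $b$ rules, because every other $W_c$ is at most $\tau$ at $\omega(\tau)$ and has slope less than $1$. The definition of $C$ and (2) then give

$$|C(\omega(t))|\le K_{\omega(\tau)}(\tau)\le\alpha/p_{\omega(\tau)}(\tau).$$

So $\beta_b\ge p_{\omega(\tau)}(\tau)$ for all $t>0$, and Lemma B(i) gives (7).

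*Case 2: $D$ is not empty.* Fix $t_0\in D$. Some claim $a\ne b$ rules at $\omega(t_0)$. Let $\tau_a$ and $\omega_a$ refer to the $a$-line through $\omega(t_0)$, and put

$$h=W_a(\omega(t_0))-\tau_a\ge0,\qquad\rho=\rho_{ab}<1.$$

Since $b\notin C(\omega(t_0))$, we have $|W_b(\omega_a)|>\tau_a$. Since $\omega_a\in E_a$, we have $W_b(\omega_a)\le\tau_a$. Therefore $W_b(\omega_a)=-u$ for some $u>\tau_a$. Following the $a$-line from $\omega_a$ to $\omega(t_0)$ gives

$$\rho h=t_0+u. \tag{8}$$

In particular $0<\rho<1$ and $h>u>\tau_a$.

Now follow the $b$-line from $\omega(t_0)$ to $\omega(\tau)\in E_b$. At the latter point $W_a\le W_b$, which reads $\tau_a+h+\rho(\tau-t_0)\le\tau$. Using (8),

$$(1-\rho)(\tau-t_0)\ \ge\ \tau_a+h-t_0\ =\ \tau_a+(1-\rho)h+u .$$

Hence

$$\tau\ge t_0+h+u. \tag{9}$$

At $\omega_a$, the coordinates of $a$ and $b$ have the distinct absolute values $\tau_a<u$. So $K_{\omega_a}(u)\ge2$, and (2) gives $p_{\omega_a}(u)\le\alpha/2$.

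In (T), the value of $Q$ at $\omega_a$ is at least its value at $\omega(t_0)$, because $Q+W_a^2$ is constant on $a$-lines. So in both models

$$p_{\omega(t_0)}\le p_{\omega_a}\quad\text{pointwise},\qquad p_{\omega(t_0)}(u)\le\tfrac12. \tag{10}$$

Let $t>t_0$. By (4), used on both lines, the $x$-components of $\omega(t)$ and $\omega_a$ are within sup-distance $h+t-t_0$. This distance bound exceeds $\tau_a$. So Lemma A and (10) give

$$\frac{\alpha}{|B(\omega(t))|}\ \ge\ p_{\omega_a}(h+t-t_0)\ \ge\ p_{\omega(t_0)}(h+t-t_0).$$

Lemma B(ii) and (9) now yield

$$E_\ell\big[\alpha/|B|\,;\,W>t_0\big]\ \ge\ P_\ell(W\ge t_0+h+u)\ \ge\ P_\ell(W\ge\tau).$$

This holds for every $t_0\in D$. Since $W$ has a density, the inequality between the outer terms also holds with $t_0$ replaced by $t_1=\sup D\le\tau$. For $t>t_1$ we have $b\in C\subseteq B$, so $\beta_b\ge\alpha/|B|$. This proves (7). ∎

Integrating Lemma C over the lines and using (3) and (6), we obtain

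$$P(\text{error})\le\sum_bP(E_b)\le\sum_bE\beta_b\le\alpha\,P(B\ne\emptyset).$$

This proves Theorem 1. ∎

**Remark (asymptotically normal statistics).** Fix $n$. Apply the procedure of model (Z) to statistics $D_N(\mu_N+Z_N)$, where $Z_N\Rightarrow N_n(0,R)$, the $D_N$ are diagonal matrices tending to the identity in probability, and the vectors $\mu_N$ are arbitrary. Then $\limsup_N P(\text{error})\le\alpha$. This covers separately studentized coordinates.

To see it, pass to a subsequence along which $\mu_N$ converges in $[-\infty,\infty]^n$ and the set of false claims is constant. With probability tending to one, the coordinates with infinite limits are rejected first and correctly. What remains is Holm's procedure on the other coordinates. Their false claims stay false in the limit, so Theorem 1 applies.

## 3. Proof of Theorem 3

Take a family of coordinates with mean zero, and let $M$ be the maximum of their absolute values. Add one coordinate $X_0=\mu+Z_0$ with $\mu>0$. The two relevant critical values satisfy

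$$P(M\le c_1)=P(M\le c_2,\ |Z_0|\le c_2)=1-\alpha. \tag{11}$$

There is no error exactly on $\{M\le c_2,|X_0|\le c_2\}\cup\{M\le c_1,X_0>c_2\}$. Hence $P(\text{error})-\alpha$ equals

$$\Delta=P(M\le c_1,\ X_0<-c_2)-P(c_1<M\le c_2,\ |X_0|\le c_2). \tag{12}$$

We find $\Delta>0$ in limiting models and then approximate, using the following stability fact. Suppose the masses of the sets $\{M\le c,Z_0\in I\}$, for intervals $I$, converge to limits that are continuous in $c$ and in the endpoints of $I$. Suppose also that the two limiting functions of $c$ in (11) are strictly increasing at $c_1$ and $c_2$. Then monotonicity shows that $c_1$, $c_2$ and $\Delta$ converge. All limits below have these properties.

We also use $G_k=\max_{l\le k}|\xi_l|/\sqrt{2\log k}$, where the $\xi_l$ are independent standard normals. It tends to $1$ in probability.

**(a)** Let $U,W$ be independent standard normals, and define $z$ by $P(|U|\le z)=1-\alpha$. Choose $b$ with $P(|U|\le b/2,\,|W|\le b)>1-\alpha$, so that $z<b/2$. Put

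$$\eta=\frac z{4b},\qquad \mu=\frac{b-z/2}{\eta},\qquad Z_0=W,\qquad M=\max\big(|U|+\eta|W|,\ b+\varepsilon|U|\big).$$

Then $b+\varepsilon z\le c_1\le c_2\le b+\varepsilon b/2$. Let $\varepsilon\to0$.

On the second event in (12), $|U|\le c_2-\eta(\mu-c_2)$, and this bound tends to $3z/4$. For small $\varepsilon$ we then have $b+\varepsilon|U|\le c_1$, so the event forces $c_1<|U|+\eta|W|\le c_2$. Its probability tends to zero.

The first event in (12) contains $\{|U|+\eta|W|\le b,\ W<-\mu-c_2\}$, because $|U|\le z/4$ there. Since $\eta(\mu+b)=b-z/4<b$, the probability of this set has a positive limit. So $\Delta>0$ for some $\varepsilon>0$.

Finally, replace the constant $b$ in $M$ by $bG_k$, with $k$ large. Then $M$ is the maximum absolute value of the centred Gaussian variables $U\pm\eta W$ and $b\xi_l/\sqrt{2\log k}\pm\varepsilon U$, and still $\Delta>0$.

**(b)** We first work with an infinite measure $\Lambda$. Under $\Lambda$, the variable $y$ has Lebesgue measure on $\mathbb R$, and $U_1,\dots,U_{16},W$ are independent $N(0,s^2)$ variables. Put

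$$Z_0=y+W,\qquad M=|y|+\max\big(\|U\|_\infty+\eta|W|,\ 1+\varepsilon\|U\|_\infty\big),\qquad\mu=\frac1{2\eta}.$$

Take $c_1=1+\varepsilon$. Define $c_2=1+\varepsilon a$ by the first equality in (11), and $\Delta$ by (12), with $\Lambda$ in place of $P$.

For fixed $a\ge1$, as $\varepsilon\to0$,

$$\frac{\Lambda(M\le1+\varepsilon a,\ Z_0\in I)}{2\varepsilon}\to E\big[a-\|U\|_\infty\,;\ \|U\|_\infty+\eta|W|\le1,\ W\in I\big].$$

As $s\to\infty$, the right side, multiplied by a factor depending only on $s$, tends to $\int_Ig_a(w)\,dw$. Here

$$g_a=a\,r^{16}-\tfrac{16}{17}r^{17},\qquad r=(1-\eta|w|)_+ .$$

In this limit (11) reads $\int_{-1}^1g_a=\int_{\mathbb R}g_1=4H$, where $H=1/(306\eta)$. So $a\sim2H$ as $\eta\to0$. The two terms of (12) become

$$\int_{-\infty}^{-\mu-1}g_1\,dw\sim5\cdot2^{-16}H,\qquad (a-1)\int_{-\mu-1}^{-\mu+1}r^{16}\,dw\sim4\cdot2^{-16}H .$$

Choosing $\eta$ small, then $s$ large, then $\varepsilon$ small, we get $\Delta>0$ under $\Lambda$. Let $v=\Lambda(M\le c_1)$.

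Replace the constant $1$ in $M$ by $G_k$ with $k$ large, keeping $v$ as the common value in (11). Still $\Delta>0$. Now $M=\max_{i\ge1}|y+\zeta_i|$, where the $\zeta_i$ run through the centred Gaussian variables $\pm U_j\pm\eta W$ and $\pm\xi_l/\sqrt{2\log k}\pm\varepsilon U_j$. Put $\zeta_0=W$. With $Y$ a further independent standard normal, define

$$Z_i=\sqrt{1-\delta^2\operatorname{Var}\zeta_i}\;\frac Y\delta+\zeta_i\qquad(i\ge0).$$

All these variables have variance $\delta^{-2}$.

As $\delta\to0$, the density of $Y/\delta$ multiplied by $\sqrt{2\pi}/\delta$ increases to $1$. The family $(\zeta_i)_{i\ge1}$ is closed under negation, so for small $\delta$ the condition $\max_{i\ge1}|Z_i|\le c$ forces $|Y/\delta|\le2c$. By dominated convergence, the relevant probabilities multiplied by $\sqrt{2\pi}/\delta$ tend to their $\Lambda$-values. Thus $\Delta>0$ at level $\alpha=1-v\delta/\sqrt{2\pi}$ for all small $\delta$. ∎

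## 4. A valid step-down rule for random fields

### 4.1 Construction

Let $\theta:S\to\mathbb R^m$ be unknown. We observe $X=\theta+Z$, where $Z$ has bounded paths. Where measurability is in question, lower bounds refer to inner probability and upper bounds to outer probability.

A Boolean combination is a function $f:\{\pm1\}^m\to\{\pm1\}$. We may assume that it depends on all its arguments. For $x\in\mathbb R^m$ and $q\ge0$, let

$$\Sigma(x,q)=\{\epsilon\in\{\pm1\}^m:\ \epsilon_jx_j\ge-q\text{ for all }j\}.$$

In this subcube, $\epsilon_j$ is the sign of $x_j$ when $|x_j|>q$, and is free otherwise. Define

$$U=\{s:f\equiv1\text{ on }\Sigma(\theta(s),0)\},\qquad\hat U(q)=\{s:f\equiv1\text{ on }\Sigma(X(s),q)\}.$$

Define $L$ and $\hat L(q)$ in the same way with $-1$. Say that $q$ *covers* if $\hat U(q)\subseteq U$ and $\hat L(q)\subseteq L$. For intersections, unions and symmetric differences, these are exactly the targets and regions of [10].

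An *$i$-edge* is a pair of sign vectors that differ only in coordinate $i$ and on which $f$ differs. Put

$$d_i(x)=\min\{q\ge0:\ \Sigma(x,q)\text{ contains an $i$-edge}\}.$$

This measures how far $x$ is from the part of the boundary where coordinate $i$ matters. It is a minimum of maxima of the functions $\pm x_j$. So it is positively homogeneous and 1-Lipschitz in the sup norm, and $d_i(x)\ge|x_i|$. For a single excursion set or a symmetric difference, $d_i(x)=|x_i|$.

For nonnegative functions $h=(h_1,\dots,h_m)$ on $S$, put

$$M_h(z)=\sup_{s,i}\big(|z_i(s)|-h_i(s)\big).$$

Let $Z^*$ be a bounded reference process, such as an independent copy of $Z$ or a bootstrap version. Let $\hat\kappa(h)$ be the $(1-\alpha)$-quantile of $M_h(Z^*)$ given the data. Define $\hat q$ as the solution of

$$q=\Psi(q),\qquad \Psi(q)=\Big[\hat\kappa\Big(\tfrac12\big(d(X)-q\big)_+\Big)\Big]_+ . \tag{13}$$

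The map $\Psi$ is nondecreasing and $\frac12$-Lipschitz. So $\hat q$ exists and is unique, and $\Psi(q)\ge q$ implies $q\le\hat q$. Iterating $\Psi$ from the simultaneous-band threshold $\hat\kappa(0)$ gives a sequence that decreases geometrically to $\hat q$. In particular, $\hat q\le\hat\kappa(0)$.

Widening an acceptance region in the less relevant coordinates is also the idea of the "zoom correction" of Zrnic and Fithian [19], which concerns inference on a winner.

For the asymptotic statements we consider $X_N=\theta_N+Z_N$ under the usual conditions.

**(A)** $S$ is a compact metric space. The processes $Z_N$ converge weakly in the sup norm to a centred Gaussian process $J$ with continuous paths and positive variances. The conditional law of $Z_N^*$ converges in probability to that of $J$ in the bounded Lipschitz metric.

**Theorem 4.**

*(a) If $Z^*$ is an independent copy of $Z$, then $P(\hat q\text{ covers})\ge1-\alpha$ for every $S$, $f$, $\theta$ and noise law.*

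*(b) Under (A), $\liminf_NP(\hat q_N\text{ covers})\ge1-\alpha$ for every sequence of signals $\theta_N$.*

*(c) Under (A), let $\theta_N=a_N\gamma$ with $a_N\to\infty$ and $\gamma$ continuous. Suppose the boundary $\mathcal B=\{(s,i):d_i(\gamma(s))=0\}$ is nonempty. Let $q_\infty$ be the $(1-\alpha)$-quantile of $\sup_{(s,i)\in\mathcal B}|J_i(s)|$. Then*

$$\hat q_N\le q_\infty+o_P(1).$$

*(d) In the setting of (c), let $\mathcal B_0$ be the set of $(s,i)\in\mathcal B$ such that $(s,j)\notin\mathcal B$ for all $j\ne i$. If $\mathcal B_0$ is dense in $\mathcal B$, then*

$$P(\hat q_N\text{ covers})\to1-\alpha .$$

*In that case, any nonnegative thresholds $\tilde q_N\le q+o_P(1)$ with $q<q_\infty$ satisfy $\limsup_NP(\tilde q_N\text{ covers})<1-\alpha$.*

The density condition always holds for a single excursion set, including signals with plateaus and tangencies. For a symmetric difference, it says that $\{\gamma_1=\gamma_2=0\}$ is nowhere dense in each zero set $\{\gamma_i=0\}$, as in an ordinary Venn diagram.

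For general $f$, it holds whenever the coordinates of $\gamma$ that vanish at a point form a map that is open at that point, as at a transversal crossing. One can then move slightly so that $\gamma_i$ stays zero while the other coordinates take the signs of a given $i$-edge.

### 4.2 A deterministic lemma

**Lemma D.** *Let $x,\theta\in\mathbb R^m$ and $q\ge0$ satisfy $|x_j-\theta_j|\le q+d_j(\theta)$ for all $j$. Then:*

*(i) every value of $f$ on $\Sigma(\theta,0)$ is also taken on $\Sigma(x,q)$;*

*(ii) $d_i(x)\le q+2d_i(\theta)$ for all $i$.*

*Proof.* Fix $r\ge0$, and let $I=\{j:d_j(\theta)>\max(r,|\theta_j|)\}$. For $\epsilon\in\Sigma(\theta,r)$, define $\epsilon'$ by replacing $\epsilon_j$ with the sign of $x_j$ for each $j\in I$, where the sign of $0$ is taken to be $1$.

First, $f(\epsilon')=f(\epsilon)$. To see this, make the replacements in order of increasing $|\theta_j|$. The vectors just before and just after replacing coordinate $j$ both lie in $\Sigma(\theta,\max(r,|\theta_j|))$. That subcube contains no $j$-edge, so $f$ does not change.

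Second, $\epsilon'\in\Sigma(x,q+2r)$. For $j\in I$ we have $\epsilon_j'x_j\ge0$. For $j\notin I$,

$$\epsilon'_jx_j\ge\epsilon_j\theta_j-q-\max(r,|\theta_j|).$$

If $|\theta_j|>r$, then $\epsilon_j\theta_j=|\theta_j|$ and the right side equals $-q$. Otherwise it is at least $-q-2r$.

Taking $r=0$ proves (i). For (ii), take $r=d_i(\theta)$. Then $i\notin I$, so an $i$-edge in $\Sigma(\theta,r)$ is mapped to an $i$-edge in $\Sigma(x,q+2r)$. ∎

### 4.3 Proof of Theorem 4

We first prove the deterministic implication

$$M_{d(\theta)}(Z)\le\hat\kappa(d(\theta))\quad\Longrightarrow\quad\hat q\text{ covers}. \tag{14}$$

Assume the left side, and put $q=\hat\kappa(d(\theta))_+$. The hypothesis of Lemma D holds at every $s$. Part (ii) gives $\frac12(d(X)-q)_+\le d(\theta)$. Since $\hat\kappa$ is nonincreasing, $\Psi(q)\ge q$, and so $\hat q\ge q$. The hypothesis of Lemma D therefore also holds with $\hat q$, and part (i) shows that $\hat q$ covers.

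**(a)** The left side of (14) has probability at least $1-\alpha$, by the definition of a quantile.

**(b)** Let $F_h$ be the distribution function of $M_h(J)$. Each $M_h$ is 1-Lipschitz. So (A) implies, for any deterministic $h_N,t_N$ and any $\varepsilon>0$,

$$F_{h_N}(t_N-\varepsilon)-o(1)\le P(M_{h_N}(Z_N)\le t_N)\le F_{h_N}(t_N+\varepsilon)+o(1). \tag{15}$$

The same bounds hold conditionally for $Z_N^*$, with $o_P(1)$ in place of $o(1)$.

Fix $0<\beta<1-\alpha$, and let $k(h)$ be the $\beta$-quantile of $F_h$. Let $\sigma_0>0$ be the least standard deviation of the $J_i(s)$, and let $2r$ be the $\beta$-quantile of $\sigma_0|N(0,1)|$. Then $k(h)\ge2r-\inf h$ and $M_h(J)\le\|J\|_\infty-\inf h$. Hence

$$F_h(k(h)-r)\ge\pi:=P(\|J\|_\infty\le r).$$

Here $\pi>0$, since a centred Gaussian law on a separable Banach space charges every ball about the origin.

The function $M_h$ is convex and Gaussian measures are log-concave [2], so $F_h$ is log-concave. Consequently, for every $h$,

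$$F_h(k(h)-\varepsilon)\ge\beta\,\pi^{\varepsilon/r}\qquad(0\le\varepsilon\le r). \tag{16}$$

Take $h_N=d(\theta_N)$ and $0<\varepsilon\le r/3$. Since $F_{h_N}(k(h_N)-\varepsilon)\le\beta<1-\alpha$, the conditional form of (15) gives $\hat\kappa_N(h_N)\ge k(h_N)-2\varepsilon$ with probability tending to one. By (14), (15) and (16),

$$\liminf_NP(\hat q_N\text{ covers})\ge\beta\,\pi^{3\varepsilon/r}.$$

Let $\varepsilon\downarrow0$ and then $\beta\uparrow1-\alpha$.

**(c)** Let $F_\infty$ be the distribution function of $\sup_{\mathcal B}|J|$. It is positive and log-concave on $(0,\infty)$. So it is continuous there, and strictly increasing wherever it is below $1$. Also $F_\infty(0)=0$. In particular $F_\infty(q_\infty)=1-\alpha$.

The sequence $\|Z_N\|_\infty+\hat\kappa_N(0)$ is bounded in probability. On the event that it is at most a constant $c$, we have $d(X_N)-\hat q_N\ge a_Nd(\gamma)-c$. On that event,

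$$\hat q_N\le\hat\kappa_N(h_N)_+,\qquad h_N=\tfrac12\big(a_Nd(\gamma)-c\big)_+ .$$

The function $h_N$ vanishes on $\mathcal B$. By compactness, it tends to infinity uniformly outside every neighbourhood of $\mathcal B$. Continuity of $J$ gives $M_{h_N}(J)\to\sup_{\mathcal B}|J|$ almost surely. By (15), $\hat\kappa_N(h_N)\to q_\infty$ in probability. Since $c$ is arbitrary, (c) follows.

**(d)** Let $0\le\tilde q_N\le q+o_P(1)$, and take $(s,i)\in\mathcal B_0$. Then $\gamma_i(s)=0$, and on $\Sigma(\gamma(s),0)$ the function $f$ depends on coordinate $i$ and on no other. In particular $s\notin U\cup L$.

With probability tending to one, $\Sigma(X_N(s),\tilde q_N)\subseteq\Sigma(\gamma(s),0)$. If also $|Z_{N,i}(s)|>\tilde q_N$, then $f$ is constant on the smaller subcube, and coverage fails at $s$. So for every finite $A\subseteq\mathcal B_0$,

$$\limsup_NP(\tilde q_N\text{ covers})\le P\Big(\max_{(s,i)\in A}|J_i(s)|\le q\Big).$$

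Let $A$ increase to a countable subset of $\mathcal B_0$ that is dense in $\mathcal B$. The right side tends to $F_\infty(q)$, which is below $1-\alpha$ when $q<q_\infty$.

By (c), we may also take $\tilde q_N=\hat q_N$ and $q=q_\infty$. This bounds the limiting coverage of $\hat q_N$ above by $1-\alpha$, and (b) gives the matching lower bound. ∎

## 5. Questions left open

Theorem 3(b) needs $\alpha$ close to $1$. We do not know whether the equal-variance step-down maximum procedure controls directional errors at conventional levels such as $0.05$. For $t$ statistics with separate variance estimates, our result on Holm's procedure is only asymptotic.
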